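\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\theoremstyle{remark}
\newtheorem*{org}{Organization}

\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\R}{\mathbb R}

\title[Fiber bundles and collapsing]{Fiber bundles over limit spaces with no proper extremal subsets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C20, 53C23}
\keywords{Alexandrov spaces, collapse, fiber bundles, extremal subsets}

\begin{document}

\begin{abstract}
Let $M$ be an Alexandrov space collapsing to a $k$-dimensional Alexandrov space $X$ with no proper extremal subsets, and let $F$ be a regular fiber.
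Perelman conjectured that $M$ is a fiber bundle over $X$.
We prove this up to a torus factor: for $N=2k^3$, the product $M\times T^N$ is a locally trivial bundle over $X$ with fiber $F\times T^N$.
If $k=2$ and $M$ is a Riemannian manifold, we show that $M$ itself is a bundle over $X$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Fix a dimension $n$ and a lower curvature bound $\kappa$.
Let $X$ be a compact Alexandrov space of dimension $k\ge1$, and let $M$ be an $n$-dimensional Alexandrov space that is $\mu$-close to $X$ via a Gromov-Hausdorff approximation $\theta:M\to X$.
If $k=n$ and $\mu$ is small, then $M$ is homeomorphic to $X$ by the stability theorem (\cite{Per:alex}, \cite{K}).
If $k<n$, one expects $M$ to fiber over $X$, with singular fibers only over the extremal subsets of $X$.
The basic case was put forward by Perelman.

\begin{conj}[\cite{Per:col}]\label{conj}
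If $X$ has no proper extremal subsets and $\mu$ is small enough, then $M$ is a fiber bundle over $X$.
\end{conj}

The known results are of two kinds.
Those of the first kind keep the hypothesis and weaken the conclusion to homotopy theory.
Perelman \cite{Per:col} obtained the homotopy exact sequence relating $M$, $X$, and a regular fiber $F$ in any prescribed range of degrees.
Fujioka \cite{F:good} obtained it in all degrees, together with a spectral sequence converging to the cohomology of $M$.

Those of the second kind produce a bundle under much stronger hypotheses on $X$.
Yamaguchi \cite{Y:col} did so when $M$ and $X$ are Riemannian manifolds.
Suppose every point of $X$ is $(k,\delta)$-strained.
Then a bundle structure was conjectured in \cite{Y:conv}, constructed in \cite{F:fibr} under a volume condition on the spaces of directions of $M$, and recently constructed by Jiang-Yao \cite{JY} for all $M$ without boundary.
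Fujioka \cite{F:iso} allowed finitely many points whose spaces of directions contain $k+1$ mutually obtuse directions.
For a surface $X$ and a Riemannian manifold $M$, this covers cone angles $>3\pi/2$.
Perelman's hypothesis allows all cone angles $>\pi$, and this case was posed as a problem in \cite{F:iso}.

Our main theorem gives a locally trivial bundle under exactly the hypotheses of \cite{Per:col} and \cite{F:good}.
Let $T^N$ denote the $N$-dimensional torus.

\begin{thm}\label{thm:main}
Suppose $X$ has no proper extremal subsets.
Let $F$ denote a regular fiber in $M$, and let $N=2k^3$ and $\varepsilon>0$.
If $\mu$ is small enough, there is a locally trivial fibration
\[G:M\times T^N\to X\]
with fiber $F\times T^N$ such that $|G(x,t),\theta(x)|<\varepsilon$ for all $(x,t)$.
\end{thm}

\begin{rem}
The proof gives $F\times T^N\subset M\times T^N$ as an actual fiber of $G$.
Hence the covering space $M\times\R^N$ is a bundle over $X$ with fiber $F\times\R^N$.
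The homotopy sequence and the spectral sequence of this bundle recover the main theorem of \cite{F:good}.
\end{rem}

Our second theorem removes the torus over surfaces and solves the problem from \cite{F:iso}.

\begin{thm}\label{thm:surf}
Suppose $k=2$, $X$ has no proper extremal subsets, and $M$ is a closed Riemannian manifold.
Let $\varepsilon>0$.
If $\mu$ is small enough, there is a locally trivial fibration $M\to X$ that is $\varepsilon$-close to $\theta$.
\end{thm}

The bound $\pi$ on the cone angles is sharp.
A flat manifold $(T^2\times S^1)/\mathbb Z_2$ collapses to a sphere with four cone points of angle $\pi$, and it is not a circle bundle over the sphere.
We do not prove Conjecture \ref{conj} in full: we cannot remove the torus when $k\ge3$, or when $k=2$ and $M$ is singular.

The difficulty in Theorem \ref{thm:main} is that a convex combination of two nearby topological submersions need not be a submersion.
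We add a small perturbation depending on the torus variable, and pass from one submersion to the other only where the derivative in that variable is invertible.
This construction is in the spirit of the wrinkled maps of Eliashberg-Mishachev \cite{EM}.
Torus factors were used to turn fibrations into bundles, up to fiber homotopy equivalence, by Casson-Gottlieb \cite{CG}.
For the general obstruction theory on manifolds, see \cite{HTW}.
Theorem \ref{thm:surf} needs geometry at all scales below that of $X$.
We show that the directions from any point of $M$ to distant points almost lie in a plane, in the expected cyclic order.

\begin{org}
Section \ref{sec:note} fixes notation and Section \ref{sec:pre} states the results that we quote.
Theorem \ref{thm:main} is proved in Section \ref{sec:prf}.
Section \ref{sec:surf}, which is independent of it, contains a splitting theorem for nonnegatively curved spaces and the proof of Theorem \ref{thm:surf}.
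\end{org}

\section{Notation and conventions}\label{sec:note}

The phrase ``$\mu$ is small enough'' refers to a bound depending on $n$, $\kappa$, $X$, and the previously chosen numbers and objects on $X$.
Since $X$ is a compact ANR, we may take $\theta$ to be continuous, at the cost of an error that tends to $0$ with $\mu$.
The composition $M\times T^N\to M\to X$ is also denoted by $\theta$.

For $U\subset X$ we put $\hat U=\theta^{-1}(U)\subset M$.
For $p\in X$, $\hat p$ is a point of $M$ with $\theta(\hat p)$ close to $p$.
If $f$ is built from distance functions on $X$, its lift $\hat f$ is given by the same formula on $M$; it is uniformly close to $f\circ\theta$.
We write $U\Subset V$ if the closure of $U$ is a compact subset of the interior of $V$.
The Euclidean cone over a circle of length $\omega\le2\pi$ is denoted by $C_\omega$ and its vertex by $o$.
Cohomology is \v Cech cohomology with $\mathbb Z_2$ coefficients.

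\section{Preliminaries}\label{sec:pre}

\subsection{Alexandrov spaces}\label{sec:alex}

We refer to \cite{BGP} and \cite{Pet} for the basic theory.
We use the following facts about a $d$-dimensional Alexandrov space $Z$ without boundary.
\begin{itemize}
\item[(A1)] A concave Lipschitz function $f$ on $Z$ has a $1$-Lipschitz gradient flow $\Phi_t$.
We have $d_pf\le\langle\nabla_pf,\cdot\rangle$.
Along the flow, $f$ increases at the rate $|\nabla f|^2$ and $|\nabla f|$ does not increase.
If $Z$ is compact, then $f$ is constant, by the existence of polar vectors (\cite[\S\S1--2]{Pet}).
\item[(A2)] $Z$ is a manifold outside a closed set of dimension $\le d-2$ (\cite{Per:mor}).
Hence $H_c^d(U)\to H^d_c(Z)$ is nonzero for every nonempty open $U\subset Z$.
In particular, if $Z$ is compact, every map homotopic to $\id_Z$ is surjective (cf.\ \cite{GP}).
\item[(A3)] If $Z$ is noncompact and nonnegatively curved, it deformation retracts onto a compact convex subset without boundary, called a soul (\cite{Per:alex}).
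\item[(A4)] At almost every point the tangent cone is $\R^d$ and a given semiconcave function has a linear differential (\cite{OS}, \cite{Per:dc}).
\end{itemize}
We also use the stability theorem in its pointed form: in a noncollapsing convergence, the approximations are close to open embeddings on bounded sets (\cite{Per:alex}, \cite{K}).

A closed set $E\subset X$ is \textit{extremal} if, for $q\notin E$, every local minimum point of $\dist_q|_E$ is a critical point of $\dist_q$ (\cite{PP}).
The boundary is extremal, and a limit of extremal subsets is extremal, even under collapse (\cite[\S4]{Pet}).
A space with no proper extremal subsets is a topological manifold (\cite{PP}).
A surface has no proper extremal subsets if and only if it has no boundary and all its cone angles exceed $\pi$.

\subsection{Submersions}\label{sec:sub}

An \textit{MCS-space} of dimension $d$ is a metrizable space in which every point has a neighborhood pointed homeomorphic to the open cone over a compact MCS-space of dimension $d-1$, the empty set having dimension $-1$.
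Alexandrov spaces are MCS-spaces (\cite{Per:mor}), and so are half-lines, open subsets of MCS-spaces, and their products.

We call a map to an $l$-manifold a \textit{submersion} if locally, up to homeomorphisms, it is the projection $\R^l\times W\to\R^l$ with $W$ an MCS-space.
A composition of submersions is a submersion.

\begin{thm}[{\cite[5.4, 6.9, 6.14]{Si}, see \cite[\S4]{K}}]\label{thm:sieb}
A proper submersion $g$ is a locally trivial fibration.
Suppose its target is an open cube $B\subset\R^l$, and an open subset of its domain is identified with $B\times W$ so that $g$ is the projection.
Then for any closed cube $J\subset B$ and any compact $W'\subset W$, there is a trivialization of $g$ over $J$ that agrees with this identification on $J\times W'$.
\end{thm}

For a Lipschitz map $h$ from a Riemannian manifold to $\R^2$, let $\partial h(x)$ be Clarke's generalized differential, the convex hull of the limits of differentials at nearby points.
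If all elements of $\partial h(x)$ are invertible on one plane $H\subset T_x$, then $h$ is a submersion near $x$.
This follows from the inverse function theorem of \cite{C}, after completing $h$ by coordinates on $H^\perp$.

\subsection{Regular admissible maps}\label{sec:adm}

An \textit{admissible map of rank $l$} has the form $f=H\circ(f_1,\dots,f_l)$.
Here $H$ is a bi-Lipschitz homeomorphism between open subsets of $\R^l$, and $f_i=\sum_\alpha\varphi_{i\alpha}(|q_{i\alpha}\cdot|)$ is a finite sum with $\varphi_{i\alpha}$ smooth, increasing, and concave.
It is \textit{regular} at $p$ if some direction at $p$ increases all $f_i$ and
\[\sum_{\alpha,\beta}\varphi'_{i\alpha}(|q_{i\alpha}p|)\,\varphi'_{j\beta}(|q_{j\beta}p|)\cos\tilde\angle q_{i\alpha}pq_{j\beta}<0\qquad(i\ne j).\]
Let $R_l\subset X$ be the set of points at which some admissible map of rank $l$ is regular.
These sets are open, $R_1\supset\dots\supset R_k$, and $R_k\ne\emptyset$.

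\begin{thm}[{\cite{Per:mor}, \cite{Per:col}, see \cite[\S3.2]{F:good}}]\label{thm:adm}
\leavevmode
\begin{enumerate}
\item A regular admissible map is a submersion, and a local homeomorphism if its rank is the dimension.
If $f$ is regular on a compact set $A\subset X$ and $\mu$ is small enough, then $\hat f$ is regular on $\hat A$.
\item Let $f$ be regular of rank $l<k$ at $p$.
Then either $f$ can be complemented by one function to a map of rank $l+1$ regular at $p$, or $p$ has arbitrarily small open neighborhoods $K$ of the following kind.
There is a homeomorphism $K\cong B\times C$, where $B\subset\R^l$ is an open cube and $C$ is the open cone of radius $a$ over a compact MCS-space, under which $f$ is the projection to $B$.
If $\rho:K\to[0,a)$ is the radial coordinate and $V=\rho^{-1}(0)$, then $p\in V$, the map $f$ is regular on $K$, and $(f,-\rho)$ is admissible, with lift $(\hat f,-\hat\rho)$, and regular on $K\setminus V$.
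\end{enumerate}
\end{thm}

We call any such $K$ a \textit{canonical neighborhood of rank $l$}, and $V$ its \textit{axis}.
Note that $K\subset R_l$ and $K\setminus V\subset R_{l+1}$.

If $f$ is regular of rank $k$ at $p$, then $f^{-1}\circ\hat f$ is a submersion near $\hat p$, close to $\theta$.
Its fiber over $p$ is called a \textit{regular fiber}.

\subsection{Strained points}

Let $\varkappa(\delta)$ denote functions, depending only on $n$ and $\kappa$, that tend to $0$ with $\delta$.

\begin{thm}[{\cite[4.1]{F:fibr}, \cite[3.1, 3.3]{F:iso}}]\label{thm:str}
Let $A\subset X$ be a domain each point of which has a $(k,\delta)$-strainer of length $>\ell$.
If $\mu$ is small enough, there is a map $g$ from a neighborhood of $\hat A$ to $X$, arbitrarily close to $\theta$, with the following property.
If $(a,b)$ is a $(1,\delta)$-strainer of length $>\ell$ at $q\in A$, then
\[\Lip(\dist_a\circ g-\dist_{\hat a})\le\varkappa(\delta)\quad\text{on }B(\hat q,\ell\delta^2).\]
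\end{thm}

\section{Proof of the main theorem}\label{sec:prf}

In this section $X$ has no proper extremal subsets, so it is a closed topological manifold.
We first show that nearby submersions can be glued after multiplying by a torus.
We then use this to lift translations along the axes of canonical neighborhoods, and show that such translations carry every point into $R_k$.

\subsection{Gluing submersions}

\begin{lem}\label{lem:v}
For $l\ge1$ there are smooth maps $v:[0,1]\times T^l\to\R^l$ and $\chi:[0,1]\times T^l\to[0,1]$, in the variables $(s,t)$, such that
\begin{enumerate}
\item $(v,\chi)=(0,0)$ for $s\le1/4$, and $(v,\chi)=(0,1)$ for $s\ge3/4$;
\item $\partial_tv$ is invertible on the closure of $\{0<\chi<1\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Take concentric open discs $D_1\Subset D_2\Subset D_3\Subset D_4$ in $T^l$.
For an open $l$-manifold, regular homotopy classes of immersions into $\R^l$ correspond bijectively to homotopy classes of framings (\cite{Ph}).
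So the standard framing of $T^l$ is realized, up to homotopy, by immersions of $T^l\setminus\bar D_1$ and of $D_4$, and these are regularly homotopic on $D_4\setminus\bar D_1$.
Cutting off, we obtain a smooth family $w_u:T^l\to\R^l$, $0\le u\le1$, with the following properties: $w_0$ is an immersion on $T^l\setminus D_2$, $w_1$ is an immersion on $\bar D_3$, and every $w_u$ is an immersion on $\bar D_3\setminus D_2$.

Let $\chi_0:T^l\to[0,1]$ be smooth, equal to $0$ on $D_2$ and to $1$ outside $D_3$.
As $s$ runs through $[1/4,3/4]$, let $(v,\chi)$ follow the path
\[(0,0)\to(w_0,0)\to(w_0,\chi_0)\to(w_1,\chi_0)\to(w_1,1)\to(0,1).\]
The middle step uses $w_u$, the others are linear, and each is made stationary near its ends.
In the second, third, and fourth steps, the closure of $\{0<\chi<1\}$ lies in $T^l\setminus D_2$, $\bar D_3\setminus D_2$, and $\bar D_3$, respectively.
\end{proof}

Let $g:Z\to\R^l$ and $\lambda:Z\to[0,1]$.
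We say that $(g,\lambda)$ is \textit{$L$-adapted} if near each point of $Z$ we can write $\lambda=\psi(g,h)$, where $(g,h)$ is a submersion to $\R^l\times\R^m$ for some $m\ge0$, and $\psi$ is continuous and $L$-Lipschitz in the $\R^l$ variable.

\begin{lem}\label{lem:glue}
For any $l$, $L$, and $\varepsilon>0$ there is $\delta>0$ with the following property.
Let an MCS-space $Z$ be the union of open sets $Z_0$ and $Z_1$, and let $(g_i,\lambda_i)$ be $L$-adapted on $Z_i$.
Suppose that
\begin{itemize}
\item $|g_0-g_1|<\delta$ and $|\lambda_0-\lambda_1|<\delta$ on $Z_0\cap Z_1$;
\item $\lambda_0=0$ on $Z_0\setminus Z_1$, and $\lambda_1=1$ on $Z_1\setminus Z_0$.
\end{itemize}
Then there is a submersion $G:Z\times T^l\to\R^l$ that is $\varepsilon$-close to $g_i$ on $Z_i\times T^l$, equals $g_0$ where $\lambda_0=0$, and equals $g_1$ where $\lambda_1=1$.
\end{lem}

\begin{proof}
Multiply the map $v$ of Lemma \ref{lem:v} by a small positive constant, so that $|v|<\varepsilon/2$ and $L|\partial_sv|<1/2$.
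Put
\[G_i(z,t)=g_i(z)+v(\lambda_i(z),t).\]
The map $(y,y',t)\mapsto(y+v(\psi(y,y'),t),y',t)$ is a local homeomorphism, since it is a contracting perturbation of the identity in $y$.
Hence each $G_i$ is a submersion.
On $(Z_0\cap Z_1)\times T^l$ define
\[G=(1-\chi)G_0+\chi G_1,\qquad\chi=\chi(\lambda_0(z),t).\]
If $\delta<1/8$, this equals $g_0$ where $\lambda_0<1/4$ and equals $g_1$ where $\lambda_1>7/8$.
So it extends by $g_0$ and $g_1$ to $Z\times T^l$, and it is a submersion near every point with $z\notin Z_0\cap Z_1$.

Let $z\in Z_0\cap Z_1$.
If $(\lambda_0(z),t)$ is not in the closure of $\{0<\chi<1\}$, then $G$ equals $G_0$ or $G_1$ near $(z,t)$.
Otherwise we use that $G$ is smooth in $t$, with derivatives continuous in $(z,t)$, and that
\[\partial_tG(z,t)=\partial_tv(\lambda_0(z),t)+O(\delta).\]
This is invertible for small $\delta$, by Lemma \ref{lem:v}(2) and compactness.
By the inverse function theorem with parameters, $(z,t)\mapsto(z,G(z,t))$ is a local homeomorphism.
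Thus $G$ is a submersion at this point too.
\end{proof}

\begin{dfn}
An open set $U\subset X$ is \textit{$N$-fibered} if, for every $\varepsilon>0$ and all small enough $\mu$, there is a submersion $\hat U\times T^N\to X$ that is $\varepsilon$-close to $\theta$.
A point is \textit{$N$-good} if it has an $N$-fibered neighborhood.
\end{dfn}

Both properties persist when $N$ increases.
Points of $R_k$ are $0$-good.

\begin{lem}\label{lem:cover}
\leavevmode
\begin{enumerate}
\item Let $U_0$ and $U_1$ be $N$-fibered, where $U_1$ is a finite disjoint union of open sets, each lying in a chart of $X$.
Then every open $U\Subset U_0\cup U_1$ is $(N+k)$-fibered.
Over a neighborhood of any prescribed point of $U\cap U_1$, the new submersion can be taken equal to the one given over $U_1$.
\item If all points of a compact set are $N$-good, then it has an $(N+k^2)$-fibered neighborhood.
\end{enumerate}
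\end{lem}

\begin{proof}
(1)
Take $\lambda:X\to[0,1]$ with compact support in $U_1$, Lipschitz in the charts, and equal to $1$ near $\bar U\setminus U_0$ and near the prescribed point.
Take an open set $U_1'\Subset U_1$ containing its support.
Let $g_i$ be submersions over $U_i$ that are very close to $\theta$.
Put $\lambda_i=\lambda\circ g_i$, and let $Z_0$ and $Z_1$ be the parts of $M\times T^N$ over $U\cap U_0$ and $U\cap U_1'$.
Then $\lambda_0=0$ on $Z_0\setminus Z_1$ and $\lambda_1=1$ on $Z_1\setminus Z_0$.
The construction of Lemma \ref{lem:glue} changes $g_0$ only over $U_1'$.
So it can be carried out in each of the charts, with $m=0$ and with the same factor $T^k$.

(2)
Since $\dim X=k$, the compact set is covered by $k+1$ open sets, each a finite disjoint union of $N$-fibered open sets lying in charts.
Apply (1) $k$ times, shrinking the sets slightly each time.
\end{proof}

\subsection{Translations along axes}

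In the next lemma the number $N'$ is the same in the hypothesis and in the conclusion.
This is what bounds the dimension of the torus.

\begin{lem}\label{lem:trans}
Let $K$ be a canonical neighborhood of rank $l$ with axis $V$.
Suppose every compact subset of $K\setminus V$ has an $N$-fibered neighborhood, and let $N'\ge N+l$.
If one point $p\in V$ is $N'$-good, then every $q\in V$ is $N'$-good.
\end{lem}

\begin{proof}
Identify $K$ with $B\times C$ and let $\tau(y,c)=(y+f(p)-f(q),c)$.
Take open cubes $B_1\Subset B_2\Subset B_3\Subset B$ with $f(p),f(q)\in B_1$, and radii $0<a_1<a_2<a_3<a$.
Fix an open neighborhood $Q$ of $q$ such that $Q$ and $\tau(Q)$ are relatively compact in $B_1\times\{\rho<a_1\}$, and $\tau(Q)$ is relatively compact in an $N'$-fibered neighborhood of $p$.
It suffices to construct, for any $\varepsilon>0$ and small enough $\mu$, an open embedding
\begin{equation}\label{eq:tau}
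\hat\tau:\hat Q\times T^{N'}\to M\times T^{N'}\quad\text{with}\quad|\theta\circ\hat\tau,\tau\circ\theta|<\varepsilon.
\end{equation}
Indeed, if $G'$ is a submersion near $p$ close to $\theta$, then $\tau^{-1}\circ G'\circ\hat\tau$ is a submersion over $Q$ close to $\theta$.
We may assume $N'=N+l$.

Take $b\in(0,a_1/4)$ such that the sets $\{y\}\times\{\rho\le4b\}$, $y\in\bar B_3$, have diameter much less than $\varepsilon$.
Let $Z_0$ and $Z_1$ be the parts of $M\times T^N$ over
\[B_3\times\{b/2<\rho<a_3\}\quad\text{and}\quad B_3\times\{\rho<3b\}.\]
By assumption there is a submersion $G:Z_0\to X$ as close to $\theta$ as we like.
Let $\psi:\R\to[0,1]$ be continuous, equal to $1$ on $(-\infty,b]$ and to $0$ on $[2b,\infty)$.
Put
\[g_0=f\circ G,\quad\lambda_0=\psi\circ\rho\circ G,\qquad g_1=\hat f,\quad\lambda_1=\psi\circ\hat\rho.\]
Both pairs are $0$-adapted by Theorem \ref{thm:adm}.
For the second pair, note that $\lambda_1$ is locally constant where $\hat\rho<b$, and that $(\hat f,\hat\rho)$ is a submersion near the remaining points.
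Lemma \ref{lem:glue} gives a submersion
\[\varphi:(Z_0\cup Z_1)\times T^l\to\R^l\]
that is close to $f\circ\theta$ and equals $f\circ G$ where $\rho\circ G\ge2b$.
From now on we regard $G$ as a map on $Z_0\times T^l$.

Let $W$ be obtained from $\varphi^{-1}(B_2)$ by removing the points where $G$ is defined and $\rho\circ G>a_2$.
Then $\varphi:W\to B_2$ is proper.
It is a submersion: along $\{\rho\circ G=a_2\}$ this holds because $(f,\rho)\circ G$ is a submersion and a half-line is an MCS-space.
Put $C'=\{2b<\rho\le a_2\}\subset C$.
By Theorem \ref{thm:sieb}, $G$ is a bundle over $B_2\times C'$.
Since $B_2$ is contractible, the open subset $G^{-1}(B_2\times C')$ of $W$ can be identified with $B_2\times W'$ so that $G=\id\times G''$ for a bundle $G'':W'\to C'$.
In this identification $\varphi$ is the projection to $B_2$.
By Theorem \ref{thm:sieb} again, $\varphi$ has a trivialization over $\bar B_1$ that agrees with this identification where $\rho\circ G\ge3b$.

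Let $\hat\tau$ be the translation by $f(p)-f(q)$ in this trivialization, restricted to $\hat Q\times T^{N'}$.
Where $\rho\circ G\ge3b$, we have $G\circ\hat\tau=\tau\circ G$.
The remaining part of $W$ lies over $\{\rho<4b\}$, and $\hat\tau$ keeps points in this part while translating $\varphi$ by $f(p)-f(q)$.
In both cases \eqref{eq:tau} holds, by the choice of $b$.
\end{proof}

The following lemma concerns $X$ only.
Its proof is a variant of Perelman's argument in \cite[2.3]{Per:col}; compare also \cite{F:cs}.

\begin{lem}\label{lem:chain}
We have $R_1=X$.
For $1\le l<k$ and $p\in R_l$, there is a finite sequence $p=p_0,\dots,p_s$ with $p_s\in R_{l+1}$, in which any two consecutive points lie on the axis of a canonical neighborhood of rank $l$.
\end{lem}

\begin{proof}
A point outside $R_1$ is critical for all distance functions, so it would form an extremal subset.

Let $E$ be the set of points of $R_l$ admitting no such sequence, and let $S$ be its closure in $X$.
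Then $S\cap R_{l+1}=\emptyset$.
If $K$ is a canonical neighborhood of rank $l$ with axis $V$, then $K\cap E$ is empty or equal to $V$.
Every point of $E$ lies on such an axis, by Theorem \ref{thm:adm}(2).
Hence $E$ is an $l$-dimensional manifold or is empty.

We claim that if $f$ is regular of rank $m\le l+1$ at $p\in S$, then $f(U\cap S)$ is a neighborhood of $f(p)$ for every neighborhood $U$ of $p$.
We use reverse induction on $m$, the case $m=l+1$ being vacuous.
Let $m\le l$.
If $f$ can be complemented at $p$, the induction hypothesis applies.
Otherwise take a canonical neighborhood $K\cong B\times C$ of $p$ in $U$, of rank $m$ and with axis $V$.

Suppose $S$ meets $K\setminus V$.
The image of $S\cap(K\setminus V)$ under $(f,\rho)$ is open in $B\times(0,a)$ by the induction hypothesis, and closed by properness.
Thus $f(S\cap K)=B$.
Suppose instead that $S\cap K\subset V$.
Then the $m$-manifold $V$ contains the nonempty $l$-manifold $E\cap K$, so $m=l$.
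Therefore $V\subset E$, and again $f(S\cap K)=B$.
This proves the claim.

The case $m=1$ shows that $\dist_q|_S$ has no local minimum at a noncritical point of $\dist_q$.
So $S$ is extremal.
It misses $R_k$, and hence it is empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $N_k=k^2$ and $N_l=N_{l+1}+l+k^2$.
We show by reverse induction on $l$ that every compact subset of $R_l$ has an $N_l$-fibered neighborhood.
For $l=k$ this is Lemma \ref{lem:cover}(2).
Assume it for $l+1$.
Then Lemma \ref{lem:trans} applies, with $N=N_{l+1}$ and $N'=N_{l+1}+l$, to all canonical neighborhoods of rank $l$.
The points of $R_{l+1}$ are $N'$-good, so by Lemma \ref{lem:chain} all points of $R_l$ are $N'$-good.
Lemma \ref{lem:cover}(2) completes the induction.

Thus $X=R_1$ is $N_1$-fibered, where $N_1=k^3+k(k-1)/2$.
Let $F$ be the fiber of $f^{-1}\circ\hat f$ over $p\in R_k$.
Apply Lemma \ref{lem:cover}(1) with $U=U_0=X$ and with $U_1$ a small neighborhood of $p$.
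Since $N_1+k\le2k^3=N$, we obtain a submersion $G:M\times T^N\to X$ that is $\varepsilon$-close to $\theta$ and equals $f^{-1}\circ\hat f$ over a neighborhood of $p$.
By Theorem \ref{thm:sieb} it is a locally trivial fibration, and $G^{-1}(p)=F\times T^N$.
\end{proof}

\section{Collapsing to surfaces}\label{sec:surf}

In this section we prove Theorem \ref{thm:surf}.
Fix $\omega\in(\pi,2\pi]$, an integer $m\ge4$, and $c>0$ with
\begin{equation}\label{eq:m}
(m-1)\omega/m>\pi+2c.
\end{equation}
Then an arc of length $\le\pi+2c$ cannot contain $m$ points at mutual distances $\ge\omega/m$.
Let $\xi_1,\dots,\xi_m$ be equally spaced points, in cyclic order, on the circle of directions of $C_\omega$.
We also regard them as points of $C_\omega$ at distance $1$ from $o$.

\subsection{A splitting theorem}

For Riemannian manifolds, the following is a special case of a theorem of Perelman \cite{Per:col}.
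We need it for Alexandrov spaces, possibly with boundary.
Related results on souls of codimension two are in \cite{L} and \cite{LR}.

\begin{thm}\label{thm:split}
Let $D$ be a nonnegatively curved Alexandrov space with asymptotic cone $C_\omega$, where $\omega>\pi$.
Then $D$ is isometric to $L\times P$, where $L$ is compact and $P$ is homeomorphic to the plane.
\end{thm}

\begin{proof}
Let $d=\dim D$.
If $d=2$, then $D$ is a plane by the stability theorem.
Assume $d\ge3$.

If $\partial D\ne\emptyset$, the rescaled boundaries subconverge to a nonempty extremal subset of $C_\omega$, which must be all of $C_\omega$.
So the double of $D$ has the same asymptotic cone, and its reflection $\iota$ acts trivially on this cone.
In this case we replace $D$ by its double; otherwise we put $\iota=\id$.
It suffices to split the new space as $L\times P$ so that $\iota$ preserves each $L\times\{y\}$.
For then $\iota=\iota_0\times\id$, and the original space is $(L/\iota_0)\times P$.

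For a ray $\gamma$ put $b_\gamma=\lim_{t\to\infty}(|\gamma(t)\cdot|-t)$.
Let $\gamma_i$ be a ray with endpoint $\xi_i$ at infinity, and put $b_i=\min\{b_{\gamma_i},b_{\iota\gamma_i}\}$.
This function is concave, $1$-Lipschitz, and $\iota$-invariant.
Let $U_i(x)\subset\Sigma_x$ be the nonempty set of directions of rays along which $b_i$ decreases with unit speed.
These rays end at $\xi_i$, and $b_i$ is, up to a constant, the distance from its sublevel sets.
Hence
\[d_xb_i(v)=-\cos|U_i(x)v|\quad(v\in\Sigma_x),\qquad|U_i(x)U_j(x)|\ge\omega/m\quad(i\ne j).\]

Call $S\subset D$ a \textit{slice} if, with the restricted metric, it is a compact Alexandrov space without boundary of dimension $\ge d-2$.
By (A1), concave functions on $D$ are constant on slices.

\smallskip
\textit{Step 1: a slice exists.}
Let $\beta$ be the infimum of $b_\gamma$ over all rays from a base point.
As $\lambda\to0$, the concave functions $w_\lambda=\min\{\lambda b_1,1+\lambda\beta\}$ on $\lambda D$ converge to $w=\min\{-\langle\xi_1,\cdot\rangle,1-|o\cdot|\}$ on $C_\omega$.
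Since $\omega>\pi$, the function $w$ has a unique maximum point $q$, and $q\ne o$.
For small $\lambda$, a regular map of rank $2$ at $q$ lifts to a trivial bundle $F\times\R^2\subset\lambda D$ over a fixed small square.
If $\varepsilon$ and then $\lambda$ are small, the convex set $K=\{w_\lambda\ge w(q)-\varepsilon\}$ satisfies $F\subset K\subset F\times\R^2$.
Hence $H^{d-2}(K)$ surjects onto $H^{d-2}(F)=H^d_c(F\times\R^2)$, which is nonzero by (A2).
The gradient flow of $\min\{w_\lambda,w(q)-\varepsilon\}$ deformation retracts $D$ onto $K$.
So $H^{d-2}(D)\ne0$, and a soul of $D$ is a slice.

\smallskip
\textit{Step 2: normal directions.}
Let $S$ be a slice of dimension $s$, let $p\in S$, and put
\[\nu_p=\{v\in\Sigma_p:|v\,\Sigma_pS|\ge\pi/2\}.\]
This is a convex set containing all $U_i(p)$.
We claim that all distances between $\nu_p$ and $\Sigma_pS$ equal $\pi/2$, and that $\dim\nu_p\le d-s-1$.
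If $s=1$, this holds because $\Sigma_p$ is the suspension over $\nu_p$.
Let $s\ge2$ and $v\in\nu_p$.
The function $f=-\cos|v\cdot|$ on $\Sigma_pS$ satisfies $f\ge0$ and $f''+f\le0$.
It is constant by (A1), and therefore zero.
At a regular point $w$ of $\Sigma_pS$, the space of directions of $\Sigma_p$ splits as $S^{s-2}*\Lambda$ with $\dim\Lambda=d-s-1$.
Sending $v$ to a direction from $w$ to $v$ defines a map $\nu_p\to\Lambda$, which is noncontracting by hinge comparison.
The claim follows.

Thus $s=d-2$, and by \eqref{eq:m} $\nu_p$ is a circle of length $\le2\pi$.
Moreover, for each $v\in\nu_p$,
\begin{equation}\label{eq:nu}
\min_id_pb_i(v)\le-\sin c,\qquad\max_id_pb_i(v)>0.
\end{equation}
Indeed, if the first inequality failed, all $U_i(p)$ would lie in an arc of length $\le\pi+2c$.
If the second failed, all $U_i(p)$ would meet the arc of radius $\pi/2$ around $v$.

Put $u_S=\min_i(b_i-b_i(S))$.
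Applying \eqref{eq:nu} and concavity along shortest paths from $S$, we get
\[u_S\le-\sin c\cdot\dist_S.\]
In particular $S=\{u_S\ge0\}$.
So a slice is determined by the values of the $b_i$ on it, distinct slices are disjoint, and $\iota$ preserves each slice.
Also $|\nabla u_S|\ge\sin c$ outside $S$.
Hence the gradient curve of $u_S$ from $x$ reaches $S$ within length $|u_S(x)|/\sin c$.
Its endpoint defines a $1$-Lipschitz retraction $r_S:D\to S$.

\smallskip
\textit{Step 3: the slices cover $D$.}
Let $\Phi_t$ be the gradient flow of a concave Lipschitz function $f$.
The map $r_S\circ\Phi_t|_S$ is $1$-Lipschitz and homotopic to $\id_S$.
By (A2) it is surjective, and hence an isometry.
So $\Phi_t|_S$ preserves distances and $\Phi_t(S)$ is a slice.
Since $f$ is constant on each $\Phi_t(S)$, all gradient curves starting in $S$ have the same speed.
Taking $f=u_{S'}$ for another slice $S'$, we see that $r_{S'}|_S$ is an isometry onto $S'$, and that the Hausdorff distance satisfies
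\begin{equation}\label{eq:dH}
d_H(S,S')\le\max_i|b_i(S)-b_i(S')|/\sin c.
\end{equation}

As all slices are isometric, their union $E$ is closed.
Suppose $x\notin E$, and let $v$ be a direction to $x$ at a nearest point $p\in E$.
Then $v\in\nu_p$, so \eqref{eq:nu} gives $\langle\nabla_pb_i,v\rangle>0$ for some $i$.
The gradient curve of $b_i$ from $p$ stays in $E$ and gets closer to $x$, a contradiction.

\smallskip
\textit{Step 4: the product.}
Let $S_x$ be the slice through $x$.
Fix a slice $L$, put $r=r_L$, and let $P$ be the set of slices with the metric $d_H$.
The map $x\mapsto(r(x),S_x)$ is a Lipschitz bijection $D\to L\times P$.
We first show that
\begin{equation}\label{eq:short}
|r(x)r(y)|^2+d_H(S_x,S_y)^2\le|xy|^2.
\end{equation}
By (A4) and the Bishop-Gromov contraction, for almost all $(x,y)$ almost every point of the shortest path $\sigma$ from $x$ to $y$ has tangent cone $\R^d$ and is a point of differentiability of all $b_i$.
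It suffices to bound the speed of the image of $\sigma$ by $1$ at such a point $z=\sigma(0)$.

Here $T_zS_z$ is a linear subspace of codimension $2$.
Write $\sigma'(0)=w'+w''$, with $w'$ tangent and $w''$ normal to it.
A blow-up at $z$ of the retraction $(r|_{S_z})^{-1}\circ r$ is a $1$-Lipschitz retraction of $\R^d$ onto $T_zS_z$, hence the orthogonal projection.
So $|r(z)r(\sigma(t))|=t|w'|+o(t)$.
By \eqref{eq:nu}, the vectors $\nabla_zb_i$ positively span the normal plane.
Write $w''=\sum\lambda_i\nabla_zb_i$ with $\lambda_i\ge0$, and let $z_t$ be the gradient curve of $\sum\lambda_ib_i$ from $z$.
Then $b_i(z_t)-b_i(\sigma(t))=o(t)$ for all $i$.
By Step 3 and \eqref{eq:dH},
\[d_H(S_z,S_{\sigma(t)})\le d_H(S_z,S_{z_t})+o(t)\le t|w''|+o(t).\]
This proves \eqref{eq:short}.

Now let $x,y\in D$, and let $z\in S_x$ satisfy $r(z)=r(y)$.
Some point of $S_x$ is within $d_H(S_x,S_y)$ of $y$.
By \eqref{eq:short}, this point is $z$, and it is the nearest point.
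By Step 2, a shortest path from $z$ to $y$ is orthogonal to $S_x$.
Hinge comparison gives $|xy|^2\le|xz|^2+|zy|^2$, which is the reverse of \eqref{eq:short}.
Thus $D=L\times P$, and $P$ is a plane by the case $d=2$.
\end{proof}

\subsection{Directions to distant points}

\begin{lem}\label{lem:circle}
There is $\eta=\eta(n,\omega,m)>0$ with the following property.
Let $\Sigma$ be an Alexandrov space of curvature $\ge1$ and dimension $<n$.
Suppose it contains $m$ points at mutual distances $\ge\omega/m$, but does not contain $Q=\lceil13/\eta\rceil$ points at mutual distances $\ge2\eta$.
Then $\Sigma$ is a circle of length $\ge\omega$.
\end{lem}

\begin{proof}
Otherwise take counterexamples $\Sigma_j$ with $\eta_j\to0$, converging to $\Sigma_\infty$.
If $\dim\Sigma_\infty\ge2$, lifting a $2$-strainer gives uniformly Lipschitz maps from $\Sigma_j$ to $\R^2$ whose images contain a fixed square.
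This yields at least $\mathrm{const}/\eta_j^2$ points at mutual distances $\ge2\eta_j$, which is impossible.
By \eqref{eq:m}, $\Sigma_\infty$ is therefore a circle.
Then $\pi_1(\Sigma_j)$ surjects onto $\mathbb Z$ for large $j$, so $\Sigma_j$ is a circle by the Myers theorem.
Its length is at least $\omega$ because of the $m$ points.
\end{proof}

\begin{prop}\label{prop:plane}
Let $(M_j,x_j)$ be complete Riemannian $n$-manifolds of curvature $\ge-\kappa_j$, where $\kappa_j\to0$, converging to $(C_\omega,o)$.
Let $\gamma_j^i$ be shortest paths from $x_j$ to points converging to $\xi_i$.
Identify $T_{x_j}M_j$ isometrically with $\R^n$, and suppose that the initial direction of $\gamma^i_j$ converges to $u_i$.
Then $u_1,\dots,u_m$ lie in a $2$-dimensional subspace, in this cyclic order on its unit circle, and $\angle(u_i,u_l)\ge|\xi_i\xi_l|$.
\end{prop}

\begin{proof}
We take limits along a fixed nonprincipal ultrafilter; assertions involving $j$ are meant for almost all $j$.
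For shortest paths $\alpha,\beta$ from $x_j$, let $\angle_t(\alpha,\beta)$ be the comparison angle $\tilde\angle\alpha(t)x_j\beta(t)$ in curvature $-\kappa_j$.
It is nonincreasing in $t$ and tends to the actual angle $\angle_0(\alpha,\beta)$ as $t\to0$.
This gives the last assertion.

A \textit{scale} is a positive sequence $s=(s_j)$ tending to $0$, and $s\ll s'$ means $s_j/s_j'\to0$.
Let $(Y_s,x)$ be the limit of $(s_j^{-1}M_j,x_j)$.
It is nonnegatively curved, and the $\gamma^i_j$ converge to rays $\gamma^i$ whose endpoints at infinity have mutual distances $\ge\omega/m$.

\smallskip
\textit{Step 1: for every scale $s$, the point $x$ has a closed convex neighborhood $D\subset Y_s$ that contains all $\gamma^i$ and splits as in Theorem \ref{thm:split}.}

Take $\eta$ and $Q$ from Lemma \ref{lem:circle} and put $\varepsilon=\eta/10$.
Let $\mathcal A$ be a finite set of sequences $\alpha=(\alpha_j)$ of shortest paths from $x_j$, of lengths $\ge\ell_j$.
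Call a radius $t\le\ell_j$ \textit{thick} for $\mathcal A$ in $M_j$ if there are $Q$ shortest paths $\sigma_a$ from $x_j$, of length $t$, with
\begin{equation}\label{eq:thick}
\angle_t(\sigma_a,\sigma_b)\ge\eta\quad(a\ne b),\qquad\angle_t(\sigma_a,\alpha_j)\ge\pi/2-\varepsilon\quad(\alpha\in\mathcal A).
\end{equation}
A radius smaller than a thick one is thick.
Call $(\mathcal A,\ell)$ a \textit{stage} if
\begin{enumerate}
\item[(i)] $\lim\angle_{\ell_j}(\alpha_j,\gamma^i_j)\ge\pi/2$ for all $\alpha\in\mathcal A$ and all $i$;
\item[(ii)] for each fixed $t\in(0,1]$, the radius $t\ell_j$ is not thick.
\end{enumerate}
The pair $(\emptyset,1/2)$ is a stage, since $M_j\to C_\omega$.
Given a stage, let $r_j$ be the supremum of the thick radii, or $0$ if there are none.
By (ii), $r_j/\ell_j\to0$.

Let $s\ll\ell$ be a scale with $\lim r_j/s_j<\infty$.
Each $\alpha\in\mathcal A$ converges to a ray in $Y_s$.
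Put
\[D=\{b_\alpha\ge-1\text{ for all }\alpha\in\mathcal A\}.\]
This is a convex neighborhood of $x$.
A ray from $x$ lies in $D$ exactly when its endpoint at infinity has distance $\ge\pi/2$ from those of all $\alpha$.
These endpoints form the link $\Sigma$ of the asymptotic cone of $D$.
By (i), $D$ contains all $\gamma^i$.
If $\Sigma$ had $Q$ points at mutual distances $\ge2\eta$, then approximating the corresponding rays would show that $ts_j$ is thick for every fixed $t$.
This contradicts the choice of $s$.
By Lemma \ref{lem:circle}, $\Sigma$ is a circle of length $\ge\omega$.
So Theorem \ref{thm:split} applies, and Step 1 holds for $s$.

If $r_j>0$, we construct the next stage.
Apply the above with $s=r$.
Then $D=L\times P$ and $\Sigma_x=\Sigma_xL*\Sigma_xP$, where we identify the factors with their copies through $x$.
The rays $\gamma^i$ lie in $P$, since $L$ is compact.
The circle $\Sigma_xP$ has length $\le2\pi$, and $Q>4\pi/\eta$.
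Therefore:
\begin{itemize}
\item[($*$)] among any $Q$ directions at $x$ with mutual angles $\ge\eta$, one has distance $>\eta/4$ from $\Sigma_xP$, and hence distance $<\pi/2-\eta/4$ from $\Sigma_xL$.
\end{itemize}
The radius $r_j/2$ is thick.
In the limit we obtain $Q$ directions at $x$ with mutual angles $\ge\eta$, making angles $\ge\pi/2-\varepsilon$ with all $\alpha\in\mathcal A$.
By ($*$), $L$ is not a point.
Choose finitely many shortest paths in $L$ from $x$ whose directions are $\varepsilon$-dense in $\Sigma_xL$.
After shortening, they have a common length $t_0$ and are limits of shortest paths from $x_j$.
Let $\mathcal A'$ be the union of $\mathcal A$ and these new sequences, and put $\ell'_j=t_0r_j/2$.

The pair $(\mathcal A',\ell')$ satisfies (i), by the product structure and monotonicity.
If (ii) failed, \eqref{eq:thick} would give $Q$ directions at $x$ with mutual angles $\ge\eta$ and at distance $\ge\pi/2-2\varepsilon$ from $\Sigma_xL$, contrary to ($*$).
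So it is a stage.
Moreover, apply ($*$) to the $Q$ directions obtained from the radius $r_j/2$.
The triangle inequality shows that one of the new paths makes an angle $\ge\eta/4-2\varepsilon=\eta/20$ with every $\alpha\in\mathcal A$.
The same bound holds for the limits of the actual angles in $\R^n$.

Successive stages thus produce unit vectors of $\R^n$ with mutual angles $\ge\eta/20$.
So after finitely many stages we have $r_j=0$.
Any scale $s$ satisfies $s\ll\ell$ at the first stage.
If $s\ll\ell$ at some stage, then either $\lim r_j/s_j<\infty$, or $s\ll\ell'$ at the next stage.
This completes Step 1.

\smallskip
\textit{Step 2: the cyclic order.}
Let $\mathcal C$ be the set of distance matrices of $m$-tuples, with mutual distances $\ge\omega/m$, on circles of length $\le2\pi$.
By \eqref{eq:m}, every gap of such a tuple is shorter than half the circle.
So two points are adjacent exactly when no third point is metrically between them.
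Hence $\mathcal C$ is a disjoint union of compact \textit{pieces}, one for each cyclic order up to reversal.

For a scale $s$, let $A^-(s)$ be the matrix of distances at infinity between the rays $\gamma^i\subset Y_s$, and let $A^+(s)$ be the matrix of their angles at $x$.
By Step 1, these rays lie in the plane $P$, where they meet only at $x$.
By the Jordan curve theorem, $A^-(s)$ and $A^+(s)$ belong to the same piece of $\mathcal C$.

The matrices $(\angle_t(\gamma^i_j,\gamma^l_j))_{i,l}$, $0\le t\le1/2$, form an arc along which every entry is monotone.
Parametrize it by the sum $\tau$ of the entries.
These arcs converge to an arc $A(\tau)$, $\tau_0\le\tau\le\tau_1$, from $(|\xi_i\xi_l|)$ to $(\angle(u_i,u_l))$.
Each scale $s$ determines an interval $I_s\subset[\tau_0,\tau_1]$, possibly a point, whose endpoints correspond to $A^\pm(s)$.
Comparable scales give the same interval.
If $s\ll s'$, then $I_s$ and $I_{s'}$ do not overlap, by monotonicity.
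Every $\tau>\tau_0$ lies in some $I_s$: choose $s_j>0$ at which the sum of the entries tends to $\tau$, and note that $s_j\to0$ since $M_j\to C_\omega$.

Let $E$ be the complement in $[\tau_0,\tau_1]$ of the interiors of the $I_s$.
Then $A(E)\subset\mathcal C$.
The piece containing $A(\tau)$ is locally constant on the closed set $E$, and is the same at both ends of each complementary interval.
So it is constant, and $(\angle(u_i,u_l))$ lies in the same piece as $(|\xi_i\xi_l|)$.

Finally, take $s$ so small that $Y_s=\R^n$ and $\gamma^i$ is the ray in the direction $u_i$.
Then $P$ is a $2$-dimensional convex subset of $\R^n$ without boundary, that is, a linear subspace.
It contains all $u_i$.
\end{proof}

From now on let $m$ be divisible by $8$.
Put $e_i=(\cos(2\pi i/m),\sin(2\pi i/m))$, and for points $a_1,\dots,a_m$ of a metric space define
\begin{equation}\label{eq:phi}
\varphi=\frac1m\sum_{i=1}^m|a_i\cdot|\,e_i.
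\end{equation}
The next corollary and lemma are modeled on the Rad\'o-Kneser-Choquet theorem for planar harmonic maps (see \cite{D}).

\begin{cor}\label{cor:rank}
There are an absolute constant $c_0>0$ and $\sigma=\sigma(n,\omega,m)>0$ with the following property.
Let $M$ be a complete Riemannian $n$-manifold of curvature $\ge-\sigma$.
Suppose $(M,x)$ is $\sigma$-close to $(C_\omega,o)$, with $a_i\in M$ being $\sigma$-close to $\xi_i$.
Then there is a plane $H\subset T_xM$ such that $|\det(A|_H)|\ge c_0$ for all $A\in\partial\varphi(x)$.
\end{cor}

\begin{proof}
Every $A\in\partial\varphi(x)$ has the form $-\frac1m\sum\langle u_i,\cdot\rangle e_i$, where $u_i$ is in the convex hull of the set of directions from $x$ to $a_i$.
Consider a sequence of such data with $\sigma\to0$, along which these sets converge to sets $U_i\subset S^{n-1}$.
It suffices to find one plane and an absolute lower bound for the limit.

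Proposition \ref{prop:plane} applies to every choice of $u_i\in U_i$.
Changing one $u_i$ changes neither the plane $H$ nor its orientation given by the cyclic order, since the other vectors determine both.
Put $w_i=u_i-u_{i+m/2}$.
Since $e_{i+m/2}=-e_i$, we have
\[\det(A|_H)=\frac1{m^2}\sum_{1\le i<l\le m/2}\sin\frac{2\pi(l-i)}m\,\det(w_i,w_l).\]
Here $\det(w_i,w_l)$ is twice the area of the convex quadrilateral with vertices $u_i$, $u_l$, $u_{i+m/2}$, $u_{l+m/2}$, so every term is positive.
At least $m^2/32$ pairs satisfy $m/8\le l-i\le m/4$.
For these pairs the vertices have mutual angles $\ge\pi/8$.
So the determinant has an absolute positive lower bound.
It is affine in each $u_i$, and hence the same bound holds on the convex hulls.
\end{proof}

\subsection{Construction of the bundle}

Let $X$ be a surface, and let $p\in X$ be an interior point of cone angle $\omega$.
For small $R>0$, take $a_i\in X$ corresponding to $\xi_i$ under the approximation between $R^{-1}X$ and $C_\omega$, and define $\varphi$ by \eqref{eq:phi}.

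\begin{lem}\label{lem:inj}
If $R$ and $r/R$ are small enough, then $\varphi$ is an open embedding on $B(p,10r)$.
\end{lem}

\begin{proof}
By invariance of domain it suffices to show injectivity.
Let $x\ne y$ be in $B(p,10r)$ and put $\Delta_i=|a_iy|-|a_ix|$.
Exchanging $x$ and $y$ if necessary, assume that the mean $t$ of the $\Delta_i$ is nonnegative.

Suppose all $\Delta_i$ equal $t$.
Then the directions from $x$ to the $a_i$ make angles at least almost $\pi/2$ with a direction to $y$.
So they lie in an arc of length at most almost $\pi$.
Their mutual angles are at least almost $\omega/m$, which contradicts \eqref{eq:m}.
Thus $I=\{i:\Delta_i>t\}$ is a nonempty proper subset.

We claim that $I$ is a cyclic interval.
Otherwise there are $i,i'\in I$ and $l,l'\notin I$ that alternate.
Consider broken shortest paths $a_ixa_{i'}$ and $a_lya_{l'}$.
Under a stability homeomorphism they are uniformly close to the paths $\xi_io\xi_{i'}$ and $\xi_lo\xi_{l'}$, which cross.
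So they meet, say at a point $z$ of $xa_i$ and $ya_l$.
The triangle inequality gives $\Delta_i\le|yz|-|xz|\le\Delta_l$, a contradiction.

Hence there are $e\in\R^2$ and $s\in\R$ such that $\langle e_i,e\rangle-s$ is positive for $i\in I$ and negative for $i\notin I$.
Then
\[m\langle\varphi(y)-\varphi(x),e\rangle=\sum_i(\Delta_i-t)(\langle e_i,e\rangle-s)>0.\qedhere\]
\end{proof}

The final gluing follows the scheme of \cite[\S3]{F:iso}.

\begin{proof}[Proof of Theorem \ref{thm:surf}]
Fix $\delta>0$ so small that all errors $\varkappa(\delta)$ below are much less than $c_0$.
The surface $X$ has no boundary, and all but finitely many of its points are $(2,\delta)$-strained (\cite{BGP}).
Let $p$ be an exceptional point, with cone angle $\omega>\pi$.
Choose $m>1/\delta$ divisible by $8$ with $(m-1)\omega/m>\pi$.
Next fix a small ratio $r/R$, and then take $R$ small.
We may assume that the balls $B(p,R)$ around the exceptional points are disjoint and that Lemma \ref{lem:inj} holds.
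We may also assume that, for small enough $\mu$, Corollary \ref{cor:rank} applies to $R^{-1}M$ and $\hat\varphi$ at every point of $B(\hat p,10r)$.

Let $q$ be a point of $C_\omega$ with $r\le|oq|\le5r$.
For all but at most one $i$, the angle at $o$ between $q$ and $\xi_i$ is at most $\omega/2-\omega/4m$.
For these $i$, the shortest path from $R\xi_i$ to $q$ extends beyond $q$ by a length $c(m)r$ with $c(m)>0$.
If $R$ is small enough, the following therefore holds in $X$ for some $\ell>0$.
At each $q$ with $r\le|pq|\le5r$, all but at most one of the points $a_i$ belong to $(1,\delta)$-strainers of length $>\ell$.

Let $A$ be the complement of the closed balls $\bar B(p,r)$.
Decrease $\ell$ so that each point of $A$ has a $(2,\delta)$-strainer of length $>\ell$, and take $g$ from Theorem \ref{thm:str}.
In a strainer chart, $g$ differs from the lifted strainer map by a $\varkappa(\delta)$-Lipschitz map.
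So its generalized differentials at a point are all $\varkappa(\delta)$-close to one orthogonal projection onto a plane.
Hence $g$ is a submersion and is locally $2$-Lipschitz.
On the annulus $\{3r/2<|\hat p\cdot|<4r\}$, the previous paragraph gives, locally,
\[\Lip(\varphi\circ g-\hat\varphi)\le\varkappa(\delta)+3/m.\]

Let $\chi$ be a Lipschitz function of $|\hat p\cdot|/r$, with values in $[0,1]$, equal to $1$ on $B(\hat p,2r)$ and to $0$ outside $B(\hat p,3r)$.
On $B(\hat p,4r)$ put
\[h=\chi\hat\varphi+(1-\chi)\,\varphi\circ g.\]
The difference $\varphi\circ g-\hat\varphi$ tends uniformly to $0$ with $\mu$.
So for small enough $\mu$ we have $\Lip(h-\hat\varphi)\le\varkappa(\delta)$ locally.
Since $\hat\varphi$ is $1$-Lipschitz, Corollary \ref{cor:rank} shows that all elements of $\partial h(x)$ are invertible on a common plane, for each $x$.
Thus $h$ is a submersion, and it is close to $\varphi\circ\theta$.

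By Lemma \ref{lem:inj} we can define $G=\varphi^{-1}\circ h$ on each $B(\hat p,4r)$, and $G=g$ outside the balls $B(\hat p,3r)$.
The two definitions agree on the overlaps.
The resulting submersion $G:M\to X$ is $\varepsilon$-close to $\theta$, and it is a locally trivial fibration by Theorem \ref{thm:sieb}.
\end{proof}

\end{document}
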